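\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\LIM}{LIM}

\title{Repeated Games with Incomplete Information on All Sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the uniform equilibrium payoffs of finite undiscounted repeated games with incomplete information and observed actions, for any number of players and any common prior. Hart (1985) described the equilibria of two-player games in which one player is informed. With two informed players, Amitai (1996) found a necessary condition and proved it sufficient under an additional assumption on the game.

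We show that the equilibrium payoffs are the zeros of one function, obtained from the stage game by repeatedly convexifying over beliefs and promised payoffs. The iteration has error $O(N^{-1/7})$ after $N$ steps. Hence polynomially many stages of communication suffice for an approximate equilibrium, and an algorithm either finds an approximate equilibrium payoff or certifies that no equilibrium exists. For two players we also give a necessary and sufficient condition for exact equilibrium payoffs, with no assumption on the payoff functions.
\end{abstract}

\section{Introduction}

In a repeated game, actions serve both to communicate and to enforce agreements. Under complete information, the folk theorem says which payoffs can be sustained. Aumann, Maschler and Stearns began the corresponding study under incomplete information in the 1960s \cite{AM}. Hart \cite{Hart} completed it for two players of whom only one has private information. Amitai \cite{Amitai2} took up the case where both do. He showed that every equilibrium generates a martingale with certain properties, and proved the converse for the games he called \emph{tight}. To our knowledge, the general problem has remained open, both for two players and for more.

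The natural description of an equilibrium is a \emph{conversation} followed by an \emph{agreement}. During the conversation, the players use actions as messages. Each stage changes the public beliefs about their types and the payoffs promised to those types. At the end, they play a sequence of actions that reveals nothing more and delivers the promises.

There are two obstacles to making this description exact. First, a conversation need not end, and a player may prolong it without ever sending a forbidden message. Holding him to his promised payoff can require the others to reveal their types, which cannot be undone. Second, with three or more players, the punishers have private information of their own and can share it only in public. They must also agree on whom to punish.

\subsection{Our Results}

Our first result characterizes the uniform equilibrium payoffs of every finite game (Theorem~\ref{thm:main}). We define an explicit function $D$ that measures how far beliefs and promises are from an agreement, and an operator $\cS$ that minimizes over one stage of conversation. A vector $v$ is an equilibrium payoff at the prior $p^0$ if and only if $\cS^N D(p^0,v)\to0$. The punishment levels in $D$ come from convexifying alternately in the beliefs about each opponent.

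We then show that this iteration converges at rate $O(N^{-1/7})$, with an exponent independent of the game (Theorem~\ref{thm:rate}). Thus every equilibrium payoff is supported within $\eps$ by a conversation of length $O(\eps^{-21})$, and the limit function is computable (Corollary~\ref{cor:alg}).

Finally, for two players, we characterize the payoffs of exact equilibria in Hart's sense (Theorem~\ref{thm:exact}). No tightness is assumed. The characterization has two conditions: the conversation converges to an agreement, and a player who manipulates it can eventually be held to his promise without further revelation.

\subsection{Related Work}

\paragraph{Undiscounted games.}
The closest works are those of Hart \cite{Hart} and Amitai \cite{Amitai2}; see \cite{Survey} for a survey of the field. Our passage from equilibria to martingales follows Hart's method. Our punishments combine Blackwell's approachability \cite{Blackwell} with the two-player minmax argument in \cite{AM}. Equilibria exist when there are two players and one is informed \cite{SST}, but may fail to exist when both are \cite{AM}. Shalev \cite{Shalev} and Koren \cite{Koren} characterize them for two players who know their own payoffs, and Renault \cite{Renault} studies three-player games with one-sided information. We allow arbitrary payoffs and any number of informed players.

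\paragraph{Cheap talk and discounting.}
Aumann and Hart developed the geometry of alternating convexification \cite{AH86} and applied it to long cheap talk \cite{AH03}. Amitai \cite{Amitai1} characterized two-sided cheap talk by martingales and showed that the answer depends on the number of messages. Our conversations are an $n$-player form of these martingales. In cheap talk no payoffs accrue while the players speak, so the first obstacle above is absent. For discounted games, H\"orner, Lovo and Tomala \cite{HLT} characterize belief-free equilibria. P\k{e}ski \cite{Peski} treats known own payoffs, assuming an open set of belief-free payoffs.

\paragraph{Identifying deviators and smoothing.}
Alon et al.\ \cite{Alon} proved that when play misses a likely target, an observer can identify the deviator. We use a martingale test for the same purpose. Its additional feature is that whether a player is flagged at a stage does not depend on the simultaneous actions of the others. Our convergence proof uses Krylov's idea of smoothing an approximate solution of a Bellman equation \cite{Krylov}.

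\section{Problem Description and Preliminaries}

There are $n\ge2$ players. Player $i$ has a finite type set $K_i$ and a finite action set $A_i$ with $|A_i|\ge2$. A type profile $k$ is drawn once from a common prior $\pi$ whose marginals $p_i^0$ have full support, and each player learns his own type. At every stage the players choose actions simultaneously. The profile $a\in A=\prod_iA_i$ is announced, and player $i$ receives the unobserved payoff $g_i(k,a)$.

Let $\gamma_i^T(\sigma)\in\R^{K_i}$ list, for each type of $i$, the expected average payoff over the first $T$ stages under the strategy profile $\sigma$. Vector inequalities are coordinatewise, and a scalar added to a vector is added to every coordinate.

\begin{definition}[Equilibrium payoffs]
A profile $\sigma$ is a \emph{uniform $\eps$-equilibrium with payoff $v=(v_i)_i$} if there is $T_0$ such that, for all $T\ge T_0$, all $i$ and all strategies $\tau_i$,
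\[
\gamma_i^T(\sigma)\ge v_i-\eps,\qquad \gamma_i^T(\tau_i,\sigma_{-i})\le v_i+\eps .
\]
We call $v$ a \emph{uniform equilibrium payoff} if such a profile exists for every $\eps>0$. We call $v$ an \emph{exact equilibrium payoff} if a single profile satisfies $\gamma_i^T(\sigma)\to v_i$ and $\limsup_T\gamma_i^T(\tau_i,\sigma_{-i})\le v_i$ for all $i$ and $\tau_i$.
\end{definition}

We may assume that types are independent \cite{Myerson}. Indeed, replacing $\pi$ by $\prod_jp_j^0$ and $g_i(k,a)$ by $g_i(k,a)\pi(k)/\prod_jp_j^0(k_j)$ changes no $\gamma_i^T$. After an affine rescaling, payoffs lie in $[0,1]$.

For beliefs $p_{-i}=(p_j)_{j\ne i}$ and $\mu\in\Delta(A)$, let $g_i(p_{-i},\mu)\in[0,1]^{K_i}$ be the expected payoff vector of $i$ when $k_{-i}\sim\prod_{j\ne i}p_j$ and, independently, $a\sim\mu$. We write $\|\cdot\|$ for the $\ell_1$ norm and $|\cdot|$ for the Euclidean norm. Lipschitz constants refer to $\|\cdot\|$. The letter $C$ denotes constants that depend only on the sets $K_i,A_i$ and on $p^0$, and can be computed from them.

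\subsection{Conversations}

A \emph{state} $z=(p,v)$ consists of a belief about each player and a promise to each type. The state space is $Z=\prod_i\Delta(K_i)\times\prod_i[0,1]^{K_i}$.

\begin{definition}[Splits and conversations]
A \emph{split} of $z=(p,v)$ consists of a product distribution $\lambda=\prod_i\lambda_i$ on $A$ and states $z^a=(p^a,v^a)$, for $a\in\supp\lambda$, such that for every $i$:
\begin{itemize}
\item[(S1)] $p_i^a$ depends only on $a_i$, and $\E_\lambda[p_i^a]=p_i$;
\item[(S2)] $\E_\lambda[v_i^a\mid a_i]=v_i$ for every $a_i\in\supp\lambda_i$.
\end{itemize}
A \emph{conversation} is a tree of histories $h$, of finite or infinite depth, labeled by states $z^h$, in which the children of each node form a split with distribution $\lambda^h$. A \emph{steering by $i$} replaces each $\lambda_i^h$ by an arbitrary distribution on its support.
\end{definition}

Let $z_t=(p_t,v_t)$ be the random state after $t$ stages. By (S1) and (S2), both $z_t$ and $p_{i,t}\cdot v_{i,t}$ are martingales. Under any steering by $i$, the pair $(p_{-i,t},v_{i,t})$ is still a martingale.

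Player $j$ \emph{follows} a split by playing $a_j$ with probability $\lambda_j(a_j)p_j^a(k_j)/p_j(k_j)$ when his type is $k_j$. If all opponents of $i$ follow a conversation, then given $k_i$ and the node $h$, their types have law $\prod_{j\neq i}p^h_j$ and their next actions have law $\lambda^h_{-i}$, whatever $i$ does.

For a bounded function $F$ on $Z$, define
\[
\cS F(z)=\inf_{\text{splits of }z}\E_\lambda[F(z^a)].
\]
Then $\cS^NF(z)$ is the infimum of $\E[F(z_N)]$ over conversations of length $N$ from $z$. The trivial split shows that $\cS^NF$ decreases with $N$. We denote its limit by $\cS^\infty F$.

\begin{lemma}\label{lem:lip}
For $z,z'\in Z$ there is an affine map $\Phi:Z\to Z$ that sends $z$ to $z'$, sends splits to splits, and satisfies $\E\|\Phi(y)-y\|\le\|z-z'\|$ for every random state $y$ with mean $z$. In particular, $\cS$ preserves $1$-Lipschitz functions.
\end{lemma}

\subsection{Punishments and agreements}

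For $x\in\Delta(K_i)$, let
\[
u_i(x,p_{-i})=\min_{y\in\prod_{j\ne i}\Delta(A_j)}\ \max_{a_i\in A_i}\ x\cdot g_i\bigl(p_{-i},(a_i,y)\bigr),
\]
and let $c_i(\cdot,p_{-i})$ be the concave envelope of $u_i(\cdot,p_{-i})$. Starting from $c_i(x,\cdot)$, take the convex envelope in one belief $p_j$ at a time, cycling through $j\ne i$. Call the decreasing limit $m_i(x,p_{-i})$. It is convex in each $p_j$ separately.

The posteriors in a split are independent, so $m_i(x,p_{-i,t})$ is a submartingale along any conversation. Also, one player can carry out any finite splitting of his belief in finitely many stages. These two facts give
\begin{equation}\label{eq:m}
m_i(x,\cdot)=\cS^\infty c_i(x,\cdot),
\end{equation}
where both sides are viewed as functions on $Z$. By Lemma~\ref{lem:lip}, $m_i$ is $1$-Lipschitz in $p_{-i}$.

\begin{lemma}\label{lem:punish}
Suppose that the opponents' types have law $p_{-i}$, and that $w\in\R^{K_i}$ satisfies $x\cdot w\ge m_i(x,p_{-i})$ for all $x$. For every $\eta>0$ there is $\sigma_{-i}$ with $\gamma_i^T(\tau_i,\sigma_{-i})\le w+\eta$ for all large $T$, uniformly in $\tau_i$. If $n=2$, there is $\sigma_{-i}$ with $\gamma_i^T(\tau_i,\sigma_{-i})\le w+C/\sqrt T$ for all $T$ and $\tau_i$.
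\end{lemma}

Lemmas~\ref{lem:lip} and~\ref{lem:punish} are proved in Appendix~\ref{app:prelim}. We measure the failure of individual rationality by
\[
R_i(z)=R_i(p_{-i},v_i)=\max_{x\in\Delta(K_i)}\bigl(m_i(x,p_{-i})-x\cdot v_i\bigr)^+ .
\]
This function is convex in $v_i$, and $R_i(z_t)$ is a submartingale along any conversation.

\begin{definition}[Agreements]
The \emph{defect} $D(z)$ is the least $d\ge0$ for which some $\mu\in\Delta(A)$ satisfies, for every $i$,
\begin{equation}\label{eq:D}
g_i(p_{-i},\mu)\le v_i+d,\qquad
p_i\cdot g_i(p_{-i},\mu)\ge p_i\cdot v_i-d,\qquad
R_i(z)\le d .
\end{equation}
A state with defect zero is an \emph{agreement}.
\end{definition}

The function $D$ is $1$-Lipschitz and takes values in $[0,1]$. At an agreement, playing $\mu$ gives every type of positive probability exactly his promise, and gives no type more.

\begin{example}[Why delay can pay]\label{ex:delay}
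Let $K_2=A_2=\{0,1\}$ with a uniform prior, and let player 1 have a single type. Put $g_1=\mathbf 1[a_2\ne k_2]$ and $g_2=0$. The promise $v_1=0$ is individually rational, since player 2 can play her type. But every $\mu$ gives player 1 the payoff $1/2$ at the prior. He therefore gains from a conversation in which he can postpone her revelation forever.
\end{example}

\section{Uniform Equilibrium Payoffs}

Put $W_N=\cS^ND$ and $W_\infty=\cS^\infty D$. Our main result identifies the equilibrium payoffs with the zeros of $W_\infty$.

\begin{theorem}\label{thm:main}
A vector $v\in\prod_i[0,1]^{K_i}$ is a uniform equilibrium payoff if and only if $W_\infty(p^0,v)=0$. More precisely:
\begin{enumerate}
\item[(a)] If there is a uniform $\eps$-equilibrium with payoff $v$, then $W_\infty(p^0,v)\le C\eps$.
\item[(b)] If $W_N(p^0,v)<\theta^3$ with $0<\theta\le1/2$, then there is a uniform $C\theta$-equilibrium with payoff $v$ whose conversation lasts at most $N$ stages.
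\end{enumerate}
\end{theorem}

The equivalence follows from (a) and (b), which we prove in turn.

\subsection{From equilibria to conversations}

Fix a profile $\sigma$, and let $\LIM$ be the limit over $T$ along a fixed free ultrafilter. Let $p_j^h$ be the posterior on $k_j$ after $h$, computed from $\sigma_j$. Let $\lambda_j^h$ be the $p_j^h$-average of player $j$'s mixed actions at $h$. For a history $h$ consistent with $\sigma_{-i}$, define
\[
w_i^h(k_i)=\sup_{\tau_i}\ \LIM\ \E_{\tau_i,\sigma_{-i}}\Bigl[\frac1T\sum_{s\le T}g_i(k,a_s)\Bigm|k_i,h\Bigr],
\]
where $\tau_i$ ranges over continuation strategies from $h$. This is defined even if $p_i^h(k_i)=0$. Since $i$ may play any action and then continue almost optimally,
\begin{equation}\label{eq:super}
w_i^h\ \ge\ \sum_{a_{-i}}\lambda_{-i}^h(a_{-i})\,w_i^{h(a_i,a_{-i})}\qquad\text{for every }a_i.
\end{equation}
Given $k_i$ and the history through stage $s$, the opponents' types have law $p_{-i,s}$. Hence, for any continuation strategy of $i$ and any stage $s$ after $h$,
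\begin{equation}\label{eq:freeze}
\Bigl|\E\bigl[g_i(k,a_s)-g_i(p^h_{-i},a_s)(k_i)\bigm|k_i,h\bigr]\Bigr|
\le\E\bigl[\|p_{-i,s}-p_{-i}^h\|\bigm|k_i,h\bigr].
\end{equation}

\begin{lemma}\label{lem:defend}
We have $x\cdot w_i^h\ge m_i(x,p_{-i}^h)$ for all $x\in\Delta(K_i)$.
\end{lemma}

\begin{proof}
Player $i$ first waits until the others have revealed almost all that they ever will. Choose a type-independent continuation strategy and a time $t$ for which $\E|p_{-i,t}|^2$ is within $\eta^2$ of its supremum over all such choices. Martingale increments are orthogonal. So every type-independent continuation after $t$ has $\E|p_{-i,s}-p_{-i,t}|^2\le\eta^2$ for all $s\ge t$.

Now draw $k_i$ from $x$, and let $i$ use the chosen strategy until $t$. At that time, write
\[
x=\sum_r\alpha_rx^r\quad\text{with}\quad\sum_r\alpha_ru_i(x^r,p_{-i,t})=c_i(x,p_{-i,t}).
\]
Player $i$ privately draws $r$, with overall probability $\alpha_r$, so that his type has law $x^r$ given $r$. At each later history $h'$ he plays an action maximizing $x^r\cdot g_i(p_{-i,t},(a_i,\lambda_{-i}^{h'}))$. The maximum is at least $u_i(x^r,p_{-i,t})$, because $\lambda^{h'}_{-i}$ is a product distribution.

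Averaged over $k_i$, this strategy induces the same law on histories as a type-independent one. By \eqref{eq:freeze}, its expected payoff at every stage after $t$ is at least $\E[c_i(x,p_{-i,t})]-C\eta$. Separate convexity gives $\E[c_i(x,p_{-i,t})]\ge\E[m_i(x,p_{-i,t})]\ge m_i(x,p_{-i}^h)$. Let $\eta\to0$.
\end{proof}

For later use, define the \emph{excess} of player $i$ by
\[
X_i(z)=\min_{\mu\in\Delta(A)}\ \max_{k_i}\ \bigl(g_i(p_{-i},\mu)(k_i)-v_i(k_i)\bigr)^+ .
\]
It vanishes when $i$ can be held to his promise without revealing anything.

\begin{lemma}\label{lem:extract}
Let $\eps\ge0$, and suppose that $w_i^\emptyset\le v_i+\eps$ and $\LIM\gamma_i^T(\sigma)\ge v_i-\eps$ for all $i$. There is an infinite conversation from $(p^0,w^\emptyset)$ such that $\limsup_t\E[D(z_t)]\le2n\eps$, and $\E[X_i(z_t)]\to0$ for every $i$ under every steering by $i$.
\end{lemma}

\begin{proof}
The nodes are the histories of positive probability, with the beliefs $p^h$ and distributions $\lambda^h$ above. We define promises $v^h\ge w^h$ recursively, starting from $v^\emptyset=w^\emptyset$. Set
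\[
v_i^{ha}(k_i)=(1-\beta)\,w_i^{ha}(k_i)+\beta,
\]
where $\beta=\beta(h,i,a_i,k_i)\in[0,1]$ is chosen to make (S2) hold. Such a $\beta$ exists by \eqref{eq:super} and $w^h\le v^h\le1$. Lemma~\ref{lem:defend} gives $R_i=0$ at every node.

Fix a steering by $i$. Let $\mu_t=\LIM\frac1T\sum_{s\le T}\P(a_s=\cdot\mid h_t)$, where $h_t$ is the node at depth $t$, and let
\[
e_t=\sup_{s\ge t}\E\bigl[\|p_{-i,s}-p_{-i,t}\|\bigm|h_t\bigr].
\]
Martingale convergence gives $\E[e_t]\to0$. Every type of $i$ can use the steering as his strategy, so \eqref{eq:freeze} yields
\begin{equation}\label{eq:mimic}
g_i(p_{-i,t},\mu_t)\le w_i^{h_t}+e_t\le v_{i,t}+e_t .
\end{equation}
Thus $\E[X_i(z_t)]\to0$.

Without steering, the law of the history is the one induced by $\sigma$, and $\mu_t$ is the same for all players. Redefine $e_t$ with $p$ in place of $p_{-i}$, so that \eqref{eq:mimic} holds for all $i$ at once. The expected payoff of $i$ at stage $s$ is $\E[p_{i,s}\cdot g_i(p_{-i,s},a_s)]$. Therefore
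\[
p_i^0\cdot v_i-\eps\le\E\bigl[p_{i,t}\cdot g_i(p_{-i,t},\mu_t)\bigr]+\E[e_t],
\qquad
\E[p_{i,t}\cdot v_{i,t}]=p_i^0\cdot w_i^\emptyset\le p_i^0\cdot v_i+\eps .
\]
The variable $Y_i=p_{i,t}\cdot(v_{i,t}-g_i(p_{-i,t},\mu_t))+e_t$ is nonnegative by \eqref{eq:mimic}, and $\E[Y_i]\le2\eps+2\E[e_t]$. Since $D(z_t)\le e_t+\sum_iY_i$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
A uniform $\eps$-equilibrium satisfies the hypotheses of Lemma~\ref{lem:extract}, so $W_\infty(p^0,w^\emptyset)\le2n\eps$. Each coordinate of $w^\emptyset$ is within $\eps$ of $v$, and $W_\infty$ is $1$-Lipschitz.
\end{proof}

\subsection{From conversations to equilibria}

A conversation with small expected defect may still have bad leaves, and a player may be able to reach them with high probability. The following test catches him while he can still be punished.

\begin{lemma}\label{lem:test}
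Let $M$ be a strictly positive martingale on a conversation. Define $L_j(\emptyset)=1$ and
\[
L_j(ha)=L_j(h)\,\frac{\sum_{a'_{-j}}\lambda^h_{-j}(a'_{-j})\,M\bigl(h(a_j,a'_{-j})\bigr)}{M(h)} .
\]
Then $L_j(ha)$ depends only on $h$ and $a_j$. Under every steering by $i$, the processes $M/L_i$ and $L_j$, for $j\ne i$, are martingales.
\end{lemma}

\begin{proof}
The fraction has mean $1$ when $a_j\sim\lambda_j^h$. For each fixed $a_i$, the mean of $M(ha)/L_i(ha)$ over $a_{-i}\sim\lambda^h_{-i}$ is $M(h)/L_i(h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Take a conversation of length $N$ from $(p^0,v)$ with $\E[D(z_N)]\le\theta^3$. Apply Lemma~\ref{lem:test} to
\[
M(h)=\theta^3+\E[D(z_N)\mid h],\qquad\text{so that}\qquad M(\emptyset)\le2\theta^3\le\theta .
\]

\medskip\noindent\textbf{The strategies.}
Player $j$ is \emph{flagged} if he plays outside $\supp\lambda_j^h$, or plays an action that takes $L_j$ above $1/\theta$. The players follow the conversation until someone is flagged, or $M>\theta$, or a leaf is reached. They then proceed as follows.
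\begin{enumerate}
\item \emph{Exactly one player $j$ is flagged.} Let $h$ be the preceding node and $a$ the last profile. The actions $a_{-j}$ determine posteriors $q=p_{-j}^{ha}$. Put
\[
\bar v_j=\sum_{a'_j}\lambda_j^h(a'_j)\,v_j^{h(a'_j,a_{-j})},\qquad
\hat v_j=\bar v_j+R_j(q,\bar v_j).
\]
The others hold $j$ to $\hat v_j+\theta$, using Lemma~\ref{lem:punish}.
\item \emph{Nobody is flagged and $M\le\theta$.} The current node $h$ is then a leaf with $D(z^h)\le\theta$. The players follow a deterministic sequence of profiles whose frequencies converge to a witness $\mu$ in \eqref{eq:D}. The first player $j$ to leave this sequence is held to $v_j^h+2\theta$.
\item In all other cases they play arbitrarily.
\end{enumerate}

\noindent\textbf{Deviations.}
Fix a type of player $i$ and any strategy for him. Until he is flagged, it acts as a steering. Let $\Pi\ge0$ be $\hat v_i$ if he is flagged, and his promise at the final node otherwise.

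Suppose that he chooses a flagging action at a node $h$. This choice is independent of $a_{-i}$, so $\bar v_i$ has mean $v_i^h$. Since $R_i$ is convex in $v_i$ and is a submartingale along the conversation,
\[
\E_{a_{-i}}\bigl[R_i(q,\bar v_i)\bigr]\le\E_{a\sim\lambda^h}\bigl[R_i(z^{ha})\bigr]\le\E[D(z_N)\mid h]\le M(h)\le\theta .
\]
Any other action preserves his expected promise, by (S2). Hence $\E[\Pi]\le v_i+\theta$.

Call the outcome \emph{bad} if some $j\ne i$ is flagged, or if nobody is flagged and $M>\theta$. In the latter case $M/L_i>\theta^2$. By Lemma~\ref{lem:test} and the maximal inequality, a bad outcome has probability at most $(n-1)\theta+2\theta$. After any other outcome, his long-run payoff is at most $\Pi+2\theta$. Only finitely many punishments are used, so uniformly in $\tau_i$,
\begin{equation}\label{eq:upper}
\gamma_i^T(\tau_i,\sigma_{-i})\le v_i+(n+4)\theta+o(1).
\end{equation}

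\noindent\textbf{The payoff.}
Without deviations, $M$ and all the $L_j$ are martingales. So case 2 fails with probability at most $n\theta+2\theta^2\le(n+1)\theta$. Since $p_{i,t}\cdot v_{i,t}$ is a martingale in $[0,1]$, the second inequality in \eqref{eq:D} gives
\[
p_i^0\cdot\gamma_i^T(\sigma)\ge p_i^0\cdot v_i-(n+2)\theta-o(1).
\]
Combine this with \eqref{eq:upper} for $\tau_i=\sigma_i$. As $p_i^0$ has full support, $\gamma_i^T(\sigma)\ge v_i-C\theta$ for all large $T$.
\end{proof}

\section{Properties of Equilibrium Conversations}

We now ask how long a conversation must be for an approximate equilibrium, and which infinite conversations support an exact one.

\subsection{The rate of convergence}

\begin{theorem}\label{thm:rate}
For every $1$-Lipschitz function $F:Z\to[0,1]$ and every $N\ge1$,
\[
0\le\cS^NF-\cS^\infty F\le CN^{-1/7}.
\]
\end{theorem}

The idea is to charge $1/N$ for each stage and smooth the resulting value function. A split of large variance can afford this charge. A split of small variance is close to independent moves by single players followed by a jointly controlled lottery, and the smoothed function is almost convex along each of these. The proof is in Appendix~\ref{app:rate}.

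\begin{corollary}\label{cor:alg}
Every uniform equilibrium payoff is the payoff of a uniform $\eps$-equilibrium whose conversation lasts $O(\eps^{-21})$ stages. Moreover, there is an algorithm that, given a rational game and a rational $\eps>0$, either outputs the payoff of a uniform $\eps$-equilibrium or correctly reports that the game has no uniform equilibrium payoff.
\end{corollary}

\begin{proof}
The first claim combines Theorems~\ref{thm:main} and~\ref{thm:rate}. For the second, note that $u_i$ is semialgebraic. By quantifier elimination, concave envelopes and $\cS$ can be computed on semialgebraic functions. Theorem~\ref{thm:rate} and \eqref{eq:m} give semialgebraic approximations of $m_i$, and hence of $D$, to any prescribed uniform accuracy. Since $\cS$ is nonexpansive in the supremum norm, a second use of Theorem~\ref{thm:rate} does the same for $W_\infty$.

Evaluate the $1$-Lipschitz function $W_\infty(p^0,\cdot)$ on a fine grid. We either find a point where it is below $(\eps/C)^3$, or certify that its minimum is positive. Theorem~\ref{thm:main} applies in both cases.
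\end{proof}

\subsection{Exact equilibria with two players}

An exact equilibrium cannot abandon the conversation with small probability. The players must keep talking and collect their payoffs in between. The next theorem shows that the kind of delay in Example~\ref{ex:delay} is the only new difficulty.

\begin{theorem}\label{thm:exact}
Let $n=2$. A vector $v$ is an exact equilibrium payoff if and only if there is an infinite conversation from $(p^0,v)$ such that:
\begin{enumerate}
\item[(C1)] $D(z_t)\to0$ almost surely;
\item[(C2)] for each $i$, under every steering by $i$, $X_i(z_t)\to0$ almost surely.
\end{enumerate}
In this case, a single profile is a uniform $\eps$-equilibrium with payoff $v$ for every $\eps>0$.
\end{theorem}

\begin{proof}
An exact equilibrium satisfies the hypotheses of Lemma~\ref{lem:extract} with $\eps=0$, and has $w^\emptyset=v$. The sequences in (C1) and (C2) are continuous functions of bounded martingales, so they converge almost surely. By that lemma, their limits are zero. For the converse, take a conversation satisfying (C1) and (C2).

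\medskip\noindent\textbf{Settled nodes.}
Since $R_i\le D$ and $R_i(z_t)$ is a submartingale, (C1) gives $R_i=0$ at every node. Let $\mathcal N$ be the null set of paths on which $D(z_t)\not\to0$. Following Ville \cite{Ville}, choose open sets $O_m\supseteq\mathcal N$ with $\P(O_m)\le2^{-m}$, and put $M(h)=1+\sum_{m\ge1}\P(O_m\mid h)$. This is a positive martingale that tends to infinity on every path in $\mathcal N$. Let $L_1,L_2$ be as in Lemma~\ref{lem:test}.

Call a node \emph{$r$-settled} if $D\le1/r$ there, or if some $j$ has $L_j\ge r$ and $X_j\le1/r$. Start at any node, and consider a steering by $i$. The martingale $M/L_i$ is almost surely bounded, so $L_i\to\infty$ almost surely on $\mathcal N$. With (C2), this shows that an $r$-settled node is reached almost surely.

The probability of reaching no such node within $N$ steps is a continuous function on the compact set of steerings, and it decreases to zero. By Dini's theorem it does so uniformly. Each depth has finitely many nodes, so we can choose $N_1,N_2,\ldots\ge1$ recursively with the following property. From any node of depth at most $N_1+\dots+N_{r-1}$, under any steering by one player, an $r$-settled node is reached within $N_r$ steps with probability at least $1-1/r$.

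\medskip\noindent\textbf{The strategies.}
Round $r$ begins with $N_r$ talking stages. The players follow the conversation until an $r$-settled node is reached, and play a fixed profile in any talking stages that remain. Let $h_r$ be the node reached. If $D(z^{h_r})\le1/r$, let $\mu_r$ be a witness for $D$. Otherwise, if $h_r$ is settled through player $j$, let $\mu_r$ attain $X_j(z^{h_r})$. If $h_r$ is not settled, choose $\mu_r$ arbitrarily.

The round ends with $r(N_1+\dots+N_{r+1})$ payoff stages. In these the players follow a deterministic sequence in which each profile $a$ occurs $s\mu_r(a)\pm|A|$ times among the first $s$ terms, for every $s$. Always choosing the profile with the largest deficit gives such a sequence.

If $i$ departs from a prescribed pure action, he is held to his current promise. If he plays outside $\supp\lambda_i^h$, his opponent moves to the node given by a fixed action in that support, and holds him to his promise there. Both punishments use the two-player part of Lemma~\ref{lem:punish}.

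\medskip\noindent\textbf{Verification.}
Fix a type and a strategy of player $i$. Once a punishment starts, keep $h_r$ equal to the node where it started. Then $\E[v_i^{h_r}]=v_i$ for all $r$. If no punishment has started, we have
\[
g_i(p_{-i}^{h_r},\mu_r)\le v_i^{h_r}+1/r
\]
unless $h_r$ is unsettled or the opponent $j$ has $L_j\ge r$. These exceptions have total probability at most $2/r$.

Let $\ell_r(T)$ count the payoff stages of round $r$ up to time $T$. The number of talking stages and the number of rounds up to $T$ are both $o(T)$. The punishment contributes a total error of at most $C\sqrt T$. Hence, uniformly in $\tau_i$,
\[
T\,\gamma_i^T(\tau_i,\sigma_{-i})\le\sum_r\ell_r(T)\,(v_i+3/r)+o(T)\le Tv_i+o(T).
\]
Without deviations, $D(z^{h_r})\le1/r$ with probability at least $1-3/r$. Since $p_{i,t}\cdot v_{i,t}$ is a martingale, $\liminf_Tp_i^0\cdot\gamma_i^T(\sigma)\ge p_i^0\cdot v_i$. With the upper bound and the full support of $p_i^0$, this gives $\gamma_i^T(\sigma)\to v_i$.
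\end{proof}

\section{Conclusion and Future Directions}

We characterized the uniform equilibrium payoffs of all finite repeated games with incomplete information and observed actions, through an iteration that converges at a polynomial rate. For two players, we also characterized the exact equilibrium payoffs.

Three questions remain. First, we do not know whether dropping (C2) from Theorem~\ref{thm:exact} can enlarge the set of payoffs, since a conversation that violates it might be replaced by another. Second, our exact characterization covers only two players, because with more players Lemma~\ref{lem:punish} gives only approximate punishments. Finally, we have not tried to optimize the exponent in Theorem~\ref{thm:rate}.

\appendix

\section{Proofs for Section 2}\label{app:prelim}

\subsection{Proof of Lemma~\ref{lem:lip}}

The corresponding fact for convex envelopes on a simplex appears in \cite{Laraki}.

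\begin{proof}
Write $z=(p,v)$ and $z'=(p',v')$. An optimal coupling gives a stochastic matrix $Q_i$ with $p_iQ_i=p_i'$ and $2\sum_kp_i(k)(1-Q_i(k,k))=\|p_i-p_i'\|$. Let $\Phi$ act on the $i$th belief by $q\mapsto qQ_i$. It moves $q$ by at most $2\sum_kq(k)(1-Q_i(k,k))$, which is linear in $q$.

Consider a promise coordinate with values $b$ in $z$ and $b'$ in $z'$. Let $\Phi$ act on it by $s\mapsto sb'/b$ if $b'<b$, by $s\mapsto1-(1-s)(1-b')/(1-b)$ if $b'>b$, and as the identity if $b'=b$. The distance moved is affine in $s\in[0,1]$ and equals $|b-b'|$ at $s=b$.

Taking expectations gives the bound. The map $\Phi$ preserves (S1) and (S2) because it acts affinely on each belief and each promise separately.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:punish}}

\begin{proof}
Let $B$ be the compact set of pairs $(q,b)$, where $q$ is a profile of beliefs about the opponents and $b\in[0,1]^{K_i}$, such that $x\cdot b\ge u_i(x,q)$ for all $x$. We claim that
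\begin{equation}\label{eq:cav}
c_i(x,q)=\min\{x\cdot b:(q,b)\in B\}.
\end{equation}
The concave envelope is the infimum of the linear majorants $b$ of $u_i(\cdot,q)$, and these are nonnegative. It remains to check that capping the coordinates of $b$ at $1$ leaves a majorant. Write $x=(1-s)x'+sx''$, with $x'$ on the uncapped coordinates and $x''$ on the capped ones. Then $u_i(x,q)\le(1-s)u_i(x',q)+s\le(1-s)x'\cdot b+s$, as required.

Suppose that the opponents' types have law $q$ and that $(q,b)\in B$. They can use Blackwell's strategy, which ignores their types. Let $G_t=\sum_{s\le t}(g_i(q,a_s)-b)$. At stage $t+1$ they play a minimizer in $u_i(x,q)$ for $x$ proportional to $G_t^+$, or anything if $G_t^+=0$. Whatever $i$ does, $\E[G_t^+\cdot(G_{t+1}-G_t)]\le0$. Thus $\E|G_T^+|^2\le|K_i|T$, and $i$ is held to $b+\sqrt{|K_i|/T}$.

Before this, the opponents may split their beliefs finitely many times, one player at a time, ignoring the actions of $i$. At each final belief $q$ they choose some $b$ with $(q,b)\in B$. Let $\mathcal V$ be the set of vectors that dominate $\E[b]$ for some such scheme. It is convex, since one opponent can toss a public coin with his first action. By \eqref{eq:cav} and the definition of $m_i$,
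\[
\inf_{w'\in\mathcal V}x\cdot w'=m_i(x,p_{-i})\qquad\text{for all }x\in\Delta(K_i).
\]
Since $\mathcal V$ is upward closed, the separation theorem places $w$ in its closure. So $w+\eta/2\in\mathcal V$, which proves the first claim.

If $n=2$, the vectors $\E[b]$ form the slice at $p_{-i}$ of the compact set $\operatorname{conv}B$. Hence $\mathcal V$ is closed and contains $w$. By Carath\'eodory's theorem, a splitting with at most $C$ outcomes suffices, and it takes at most $C$ stages to announce. This proves the second claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:rate}}\label{app:rate}

\begin{proof}
Put $\rho=N^{-1/7}$. We may assume that $\rho$ is small. Let
\[
U(z)=\inf\ \E\bigl[F(z_\tau)+\rho^7\tau\bigr],
\]
where the infimum is over conversations from $z$ and bounded stopping times $\tau$. Then $U\le F$, and $U$ is $1$-Lipschitz by Lemma~\ref{lem:lip}. Stopping at $\min(\tau,N)$ and using $\P(\tau>N)\le\E[\tau]/N$ gives $\cS^NF\le U$. For every split,
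\begin{equation}\label{eq:bellman}
U(z)\le\rho^7+\E[U(z^a)].
\end{equation}
It suffices to prove that $U\le\cS^\infty F+C\rho$.

\medskip\noindent\textbf{Elementary directions.}
Within the directions parallel to $Z$, let $V_0$ consist of those that change only promises. For $1\le i\le n$, let $V_i$ consist of those that change only $p_i$ and the promises $v_j$ with $j\ne i$. Two states whose difference lies in one of these subspaces form a split of their midpoint. For $V_i$, player $i$ tosses a fair coin. For $V_0$, players 1 and 2 each toss one, and the parity selects the state.

Let $\hat Z$ be the state space with promises allowed to be any real numbers. Write $[v]$ for $v$ with its coordinates truncated to $[0,1]$, and extend $U$ by
\[
U(p,v)=U(p,[v])+\|v-[v]\|=\min_{v':\,(p,v')\in Z}\bigl(U(p,v')+\|v-v'\|\bigr).
\]
The two expressions agree because $U$ is $1$-Lipschitz, and the extension is again $1$-Lipschitz. If $z\pm e\in\hat Z$ with $e\in V_i$ for some $0\le i\le n$, the two truncated states still differ by a vector in $V_i$. Apply \eqref{eq:bellman} to them, and use their midpoint in the minimum above. This gives
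\begin{equation}\label{eq:mid}
U(z)\le\rho^7+\tfrac12U(z+e)+\tfrac12U(z-e).
\end{equation}

\noindent\textbf{Smoothing.}
Let $\xi$ have a fixed smooth density with compact support in the relative interior of $Z$, and put
\[
\tilde U(z)=\E\bigl[U((1-\rho)z+\rho\xi)\bigr].
\]
This is defined at all points of the affine hull within distance $\rho/C$ of $\hat Z$. Since $U$ is Lipschitz, the third derivatives of $\tilde U$ are bounded by $C\rho^{-2}$, and $|\tilde U-U|\le C\rho$ on $Z$. The maps $z\mapsto(1-\rho)z+\rho\xi$ preserve splits. So $\tilde U$ satisfies \eqref{eq:bellman} on $Z$, and satisfies \eqref{eq:mid} wherever it is defined.

Use \eqref{eq:mid} with $|e|=\rho^3$. By Taylor's theorem, at every point of $\hat Z$ the second derivative of $\tilde U$ in a unit direction of any $V_i$ is at least
\[
-2\rho^7/\rho^6-C\rho^{-2}\rho^3\ge-C\rho .
\]
Hence, for a suitable constant $C_1$, the function $\Psi(z)=\tilde U(z)+C_1\rho|z|^2$ is convex on $\hat Z$ along each of $V_0,\dots,V_n$.

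\medskip\noindent\textbf{General splits.}
We claim that every split with variance $\nu=\E|z^a-z|^2$ satisfies
\begin{equation}\label{eq:almost}
\E[\Psi(z^a)]\ge\Psi(z)-C\rho\nu .
\end{equation}
If $\nu\ge\rho^6$, this follows from \eqref{eq:bellman}. Otherwise, put
\[
d_i=\E[z^a-z\mid a_i]\quad(1\le i\le n),\qquad y=z+\sum_{i=1}^nd_i,\qquad d_0=z^a-y .
\]
By (S1) and (S2), we have $d_i\in V_i$ for $0\le i\le n$. The vectors $d_1,\dots,d_n$ are independent with mean zero, and $\E[d_0\mid a_i]=0$ for every $i$. All $n+1$ vectors are orthogonal in $L^2$, so each has second moment at most $\nu$.

Jensen's inequality, applied to $d_1,\dots,d_n$ in turn, gives $\E[\Psi(y)]\ge\Psi(z)$. Convexity along $V_0$ gives $\Psi(z^a)\ge\Psi(y)+\nabla\Psi(y)\cdot d_0$. The bound on third derivatives yields
\[
\Bigl|\nabla\Psi(y)-\nabla\Psi(z)-\sum_{i=1}^n\bigl(\nabla\Psi(z+d_i)-\nabla\Psi(z)\bigr)\Bigr|
\le C\rho^{-2}\sum_{1\le i<j\le n}|d_i|\,|d_j| .
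\]
Each term subtracted from $\nabla\Psi(y)$ depends on at most one action, so it is orthogonal to $d_0$. By Cauchy--Schwarz and independence, $\E[|d_i||d_j||d_0|]\le\nu^{3/2}$. Therefore
\[
\E[\nabla\Psi(y)\cdot d_0]\ge-C\rho^{-2}\nu^{3/2}\ge-C\rho\nu ,
\]
which proves \eqref{eq:almost}.

\medskip\noindent\textbf{Summing over stages.}
Take a conversation of any length $t$ from $z$. The expected variances of its splits sum to $\E|z_t-z|^2\le C$. Summing \eqref{eq:almost} gives $\Psi(z)\le\E[\Psi(z_t)]+C\rho$. Since $|\Psi-U|\le C\rho$ on $Z$ and $U\le F$, we obtain $U(z)\le\E[F(z_t)]+C\rho$. Taking the infimum over conversations completes the proof.
\end{proof}

\end{document}
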